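\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title[Branched structures]{Branched geometric structures with prescribed holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 \textit{Mathematics Subject Classification.} 57M50, 57M12, 57Q20}

\begin{abstract}
Let $M$ be a closed connected oriented PL manifold of dimension $n\geq3$. Let $\rho$ be a representation of $\pi_1(M)$ by orientation preserving isometries of hyperbolic $n$-space or by translations of $\R^n$. If the image of $\rho$ is not discrete, we prove that $\rho$ is the holonomy of a branched structure on $M$ if and only if its volume is positive. If the image is a torsion-free lattice, it suffices that the volume be at least $n$ times the covolume, and the constant $n$ is optimal. This extends Haupt's theorem on periods of abelian differentials to all dimensions. As an application we describe cobordism classes of branched coverings by stable homotopy groups.
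\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected oriented PL manifold of dimension $n$. Let $(G,X)$ be either $(\mathrm{Isom}^+(\mathbb H^n),\mathbb H^n)$ or the group of translations acting on $\R^n$. Given $\rho:\pi_1(M)\to G$, let $\Gamma$ denote its image and $\widehat M$ the covering associated to its kernel. Triangulate $M$ and map the vertices of $\widehat M$ equivariantly into $X$. We obtain an equivariant map $f:\widehat M\to X$ which sends each simplex onto the convex hull of the images of its vertices. The sum of the signed volumes of these images, taken over the $n$-simplices of $M$, depends only on $\rho$ and is denoted by $\vol(\rho)$.

We call $f$ a \emph{branched structure with holonomy $\rho$} if it embeds every $n$-simplex preserving the orientation. Then $M$ is a hyperbolic or flat cone-manifold whose cone angles are multiples of $2\pi$, and $f$ is its developing map. In other words, $f$ may ramify but has no folds. The holonomy problem asks which $\rho$ occur. Clearly $\vol(\rho)>0$ is necessary. Our main result is the following.

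\begin{theorem}\label{main}
Let $n\geq3$ and assume that $\Gamma$ is not discrete. Then $\rho$ is the holonomy of a branched structure on $M$ if and only if $\vol(\rho)>0$.
\end{theorem}

If $\Gamma$ is discrete and torsion-free and $\vol(\rho)>0$, then $N=X/\Gamma$ is closed, and $\rho$ is induced by a map $M\to N$ of degree $\vol(\rho)/\vol(N)$. A branched structure is a branched covering homotopic to this map. Here positivity does not suffice. The threshold turns out to be the same for every target, geometric or not.

\begin{theorem}\label{cover}
Let $N$ be a closed connected oriented PL manifold of dimension $n\geq3$.

(i) Every map $M\to N$ of degree $d\geq n$ which is surjective on $\pi_1$ is homotopic to a PL branched covering.

(ii) For each $d$ with $1\leq d<n$, this fails for some $M$ and some such map.
\end{theorem}

For translations the two theorems read as follows.

\begin{corollary}\label{haupt}
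Let $u_1,\dots,u_n\in H^1(M;\R)$ satisfy $v=\langle u_1\cdots u_n,[M]\rangle>0$, where $n\geq3$. If the periods of $(u_1,\dots,u_n)$ form a lattice $\Gamma$, assume that $v\geq n\vol(\R^n/\Gamma)$. Then the $u_i$ are represented by closed forms $\omega_i$, constant on the simplices of some triangulation, such that $\omega_1\wedge\dots\wedge\omega_n>0$ on every $n$-simplex. The constant $n$ cannot be replaced by $n-1$.
\end{corollary}

For $n=2$ these are the conditions in the theorem of Haupt \cite{Ha} (see also \cite{Ka}). The holonomy problem for complex projective surfaces was solved in \cite{GKM}. For branched hyperbolic surfaces, and in particular for dense representations, it has been studied in \cite{Ta}, \cite{Go} and \cite{Ma}. We know of no earlier criterion for nondiscrete $\Gamma$ when $n\geq3$. The case $n=3$ of Theorem \ref{cover} (i) is due to Edmonds \cite{Ed}, and we quote it. Branched coverings of particular $4$-manifolds have been constructed in \cite{Pi}, \cite{PZ} and \cite{BPZ}. Our proof of (ii) adapts the cup length argument of Berstein and Edmonds \cite{BE1}. We do not treat surfaces or lattices with torsion, and we do not decide individual maps of degree less than $n$.

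Ando \cite{An} classified maps without prescribed singularities up to cobordism by applying a relative homotopy principle in the two dimensions $n$ and $n+1$. In equal dimensions the principles used there require that folds be allowed, whereas folds are what we must exclude. We run the passage between homotopy and cobordism in the opposite direction. We first remove the folds by a cobordism, and then make this cobordism a product. For coverings this gives a relative existence theorem (Proposition \ref{rel}), to which Ando's argument applies. Call two branched coverings of $N$ \emph{cobordant} if they are the ends of a branched covering of $N\times[0,1]$, and write $\Omega_n(Y)=\pi_n(MSPL\wedge Y_+)$ for oriented PL bordism.

\begin{theorem}\label{cob}
Let $n\geq3$.

(i) For $N$ as above and $d\geq n+1$, the cobordism classes of $d$-fold branched coverings of $N$ correspond bijectively to the elements of degree $d$ in $\Omega_n(N)$.

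(ii) Let $\Gamma\subset G$ be finitely generated and not discrete. An element of $\Omega_n(K(\Gamma,1))$ is represented by a nonempty manifold with a branched structure if and only if its volume is positive.
\end{theorem}

In Section 3 we show how to cancel the $1$-handles of a cobordism. Theorem \ref{main} is proved in Section 4. In Sections 5 and 6 we lower the degree of a covering and extend coverings over discs. Theorems \ref{cover} and \ref{cob} are proved in Sections 7 and 8 respectively.

\section{Preliminaries}

Manifolds are PL and oriented. They are compact, except for $X$ and covering spaces. We refer to \cite{RS} for general position, regular neighborhoods and handles. We use the projective model of $\mathbb H^n$, and parametrize a geodesic simplex by radial projection of an affine simplex in $\R^{n,1}$. Geodesic polyhedra are then linear polyhedra both in $M$ and in the model. Hence PL constructions over a polyhedral ball of $X$ produce complexes of geodesic simplices. We regard such a complex as a PL manifold through its triangulation.

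A PL map of $n$-manifolds is \emph{positive} if it embeds each $n$-simplex of some triangulation preserving the orientation. A positive map $f:M\to N$, with $N$ connected and $f^{-1}(\partial N)=\partial M$, is a \emph{branched covering}. Here $M$ may be disconnected. Make $f$ simplicial. Two $n$-simplices with a common facet have different images. Hence the number of $n$-simplices which contain $x$ and lie over a given $n$-simplex containing $f(x)$ does not depend on the latter. This is the \emph{local degree} at $x$. The local degrees in a fiber add up to the degree $d$. We call $x$ \emph{regular} if its local degree is $1$, that is, if $f$ is a homeomorphism near $x$. The other points are \emph{singular}, and form a subcomplex of codimension at least $2$.

\begin{definition}
Let $r_f(y)$ be $d$ minus the number of regular points over $y$. We call $f$ \emph{moderate} if $\{y\mid r_f(y)\geq k\}$ has codimension at least $k$ in $N$ for every $k$. Equivalently, $r_f\leq n-j$ on each open $j$-simplex.
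\end{definition}

We will use the following properties.

(2-i) Local degrees are unchanged by restriction to the boundary, or to a covering of a submanifold of codimension $0$. Hence a covering pasted from moderate coverings of such submanifolds is moderate.

(2-ii) If $f$ is moderate, so is $f\times id_{[0,1]}$. The cone on a moderate covering $S^m\to S^m$ of degree at most $m+1$ is moderate.

(2-iii) By the \emph{cells} of a triangulated manifold $N$ we mean the dual cells of its simplices in $N$ and in $\partial N$. If $f$ is simplicial and nondegenerate and $f^{-1}(\partial N)=\partial M$, then the preimage of a cell $\tau$ is a disjoint union of cells of the same dimension. If $f$ is moderate and $N$ is closed, then $f^{-1}(\tau)\to\tau$ is moderate, since $\tau$ is transverse to all simplices.

A \emph{$0$-surgery} removes the interiors of two disjoint $n$-balls in $\Int M$ and identifies their boundaries so that the result is oriented. Its trace is $M\times[0,1]$ with a $1$-handle.

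We next recall the symmetric handles of Montesinos \cite{Mo}. Let $p=1$ or $2$, $p+q=n+1$, $q\geq1$ and $H=D^p\times D^q$. Let $\iota$ change the sign of the first coordinate of both factors. Set $P=\partial D^p\times D^q$ and $P'=D^p\times\partial D^q$. Then $H/\iota=D^2\times D^{p-1}\times D^{q-1}$ is a ball, and
\[
P/\iota=(J\times D^{p-1}\cup D^2\times\partial D^{p-1})\times D^{q-1}
\]
for an arc $J\subset\partial D^2$. Thus $P/\iota$ and $P'/\iota$ are complementary balls in $\partial(H/\iota)$. The double covering $P\to P/\iota$ is trivial for $p=1$, and is branched along two parallel $(n-2)$-discs for $p=2$.

\begin{lemma}\label{handle}
Suppose that a positive map $f:M\to N$ restricts on $P\subset\Int M$ to this double covering of a ball $\Delta$.

(i) The manifold obtained by replacing $P$ with $P'$ has a positive map $f'$ which agrees with $f$ outside $P'$ and maps $P'$ onto $\Delta$.

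(ii) If $f$ is a moderate covering with no other singular points over $\Delta$, then $f'$ is moderate, and the trace of the surgery is a moderate covering of $N\times[0,1]$ with ends $f$ and $f'$.
\end{lemma}

\begin{proof}
Attach $H/\iota$ to $\Delta\times[0,1]$ along $\Delta\times1$. Identify the resulting ball with $\Delta\times[0,1]$ relative to $\Delta\times0\cup\partial\Delta\times[0,1]$. This maps $P\times[0,1]\cup H$ onto $\Delta\times[0,1]$ as a double covering branched in codimension $2$. Use $f\times id$ on the rest of the trace.
\end{proof}

\section{Vanishing circles}

Let $n\geq3$ and let $M$ be connected. We deal with two cases at the same time.

(A) $X$ is the universal covering of a connected manifold $N$, possibly with boundary, and $\Gamma=\pi_1(N)$. A \emph{solution} is a moderate covering $M\to N$ of degree at least $3$ which is surjective on $\pi_1$.

(B) $X$ is as in the Introduction and $\Gamma\subset G$ is not discrete. A \emph{solution} is a branched structure on $M$ whose holonomy has image $\Gamma$.

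In both cases a solution is an equivariant map $f:\widehat M\to X$, where $\widehat M$ is a connected $\Gamma$-covering of $M$. Its generic fiber has at least three points. In (B) this is because $\Gamma$ has elements arbitrarily close to $1$. Let $S\subset\widehat M$ be the singular set. A point of $\Int X$ is \emph{ordinary} if it is outside $f(S)$ and has trivial stabilizer. It is \emph{simple} if exactly one point of $S$ lies over it, and this point has local degree $2$ and is interior to an $(n-2)$-simplex. In (A) all interior points of singular $(n-2)$-simplices have simple images.

\begin{lemma}
In (B) we can modify $f$, keeping $M$ and $\rho$, so that almost all points of each singular $(n-2)$-simplex have simple images.
\end{lemma}

\begin{proof}
Let an $(n-2)$-simplex $\sigma$ have local degree $e>2$. Take a small transverse $2$-disc $D$ at its barycenter which covers a disc $e$ times. Replace this covering, relative to $\partial D$, with one having $e-1$ singular points of local degree $2$, and take the join with $\partial\sigma$. The sets $\partial\sigma*D$ have disjoint interiors, so we can do this for all $\sigma$.

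Now triangulate again and move the vertices slightly and equivariantly into general position. Positivity and local degrees are preserved. Let $\sigma\neq\sigma'$ be $(n-2)$-simplices of $\widehat M$, and let $w$ be a vertex of $\sigma'$ outside $\sigma$. At most one vertex $v$ of $\sigma$ is in the orbit of $w$, and generically $f(v)\neq f(w)$. The other vertices of $\sigma$ move independently. Hence $f(w)$ is outside the plane of $f(\sigma)$, and $f(\sigma)\cap f(\sigma')$ has dimension less than $n-2$.
\end{proof}

We assume this from now on. The points of $\Int X$ which are not ordinary lie in countably many polyhedra of codimension $2$, so generic polygonal paths avoid them. Such paths lift uniquely from any initial point. In (B) this follows from the completeness of $\widehat M$.

Let $\alpha$ be an embedded polygonal arc in $X$ with simple ends and ordinary interior, disjoint from its translates by $\Gamma\setminus\{1\}$. If two lifts of $\alpha$ meet over both ends, then their union projects to an embedded circle $C\subset M$. We call $C$ a \emph{vanishing circle}, and corresponding points of the two lifts \emph{twins}. A thin regular neighborhood $\Delta$ of $\alpha$ consists of two standard balls about the ends joined by a $1$-handle. Hence a regular neighborhood of $C$ covers $\Delta$ as in Lemma \ref{handle} with $p=2$.

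\begin{lemma}\label{van}
Every loop of $M$ which lifts to a loop of $\widehat M$ is freely homotopic to a vanishing circle.
\end{lemma}

\begin{proof}
Fix a generic point $y$ and set $F=f^{-1}(y)$. A \emph{tail} is a polygonal path $\alpha$ from $y$ through ordinary points to a simple point. Exactly two of its lifts $\alpha_x$, $\alpha_{x'}$, starting at $x,x'\in F$, have a common end. For $x\neq x'$ let $R(x,x')$ be the set of homotopy classes in $\widehat M$ of the paths $\alpha_x\alpha_{x'}^{-1}$ so obtained. The \emph{meridian} of $\alpha$ follows $\alpha$, goes round a small circle linking the branch locus, and returns. Its lifts from $x$ and $x'$ represent $\alpha_x\alpha_{x'}^{-1}$ and its inverse. Its lift from any given third point is a null-homotopic loop if the circle is small enough.

\emph{Step 1. Every path $p$ between points of $F$ is homotopic to a product of elements of the sets $R$.} In (A), move $p$ off $f^{-1}(f(S))$. Since $X$ is simply connected, $f\circ p$ is homotopic in $X\setminus f(S)$ to a product of meridians, and we lift this homotopy.

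In (B), take $p$ polygonal and generic. Let $\ell_s$ be the lift from $p(s)$ of the geodesic from $f(p(s))$ to $y$. These lifts have bounded length, so they lie in a finite subcomplex. By general position they miss $S$ except for finitely many $s$, at which the family crosses one singular $(n-2)$-simplex transversely. The class of $p|_{[0,s]}\,\ell_s$ is constant between these values, and at each of them it is multiplied by an element of a set $R$. It is trivial for $s=0$ and equals $[p]$ for $s=1$.

\emph{Step 2. If $x,x',x''$ are distinct, then $R(x,x')R(x',x'')\subset R(x,x'')$.} Let $a\in R(x,x')$ and $b\in R(x',x'')$ come from tails $\alpha$ and $\beta$. Let $\mu$ be the meridian of $\beta$. The lifts of the tail $\mu\alpha$ from $x$ and $x''$ are homotopic to $\alpha_x$ and $b^{-1}\alpha_{x'}$. Thus this tail gives $ab$.

Since $\widehat M$ is connected, Steps 1 and 2 show that no $R(x,x')$ is empty.

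\emph{Step 3. $R(x,x')$ contains all classes of paths from $x$ to $x'$.} Write such a class as a shortest product. By Step 2 its factors go back and forth between $x$ and $x'$. Suppose that it begins with three factors $a_1a_2a_3$. Take a third point $z\in F$ and $b\in R(x',z)$. By Step 2 we have successively
\[
a_1b\in R(x,z),\qquad b^{-1}a_2\in R(z,x),\qquad b^{-1}a_2a_3\in R(z,x'),
\]
and so $a_1a_2a_3\in R(x,x')$. This contradicts minimality, so there is only one factor.

Now let $\gamma$ be a loop at $x$ and take $a\in R(x,x')$. Let tails $\alpha$ and $\beta$ give $\gamma a$ and $a$. Two lifts of $\alpha^{-1}\beta$ form a loop freely homotopic to $\gamma$. Since $n\geq3$, $\Gamma$ is countable and the fixed sets of its nontrivial elements have codimension at least $2$, a small generic perturbation makes this arc embedded and disjoint from its translates.
\end{proof}

For $n=3$ we also need the following theorem of Berstein and Edmonds \cite[Section 6]{BE2}. A covering of a surface is \emph{simple} if $r_f\leq2$.

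\begin{theorem}\label{be}
Let $W$ be a connected $3$-manifold with connected boundary. Every simple branched covering $\partial W\to S^2$ of degree at least $3$ extends to a branched covering $W\to D^3$.
\end{theorem}

\begin{proposition}\label{cancel}
Let $n\geq4$ in (A) and $n\geq3$ in (B). Let $\pi_1(M)\to\Gamma$ be surjective and let $f_0:\widehat M\to X$ be equivariant. Let $M'$ be obtained from $M$ by $0$-surgeries. Suppose that the $\Gamma$-covering and $f_0$ extend over the trace, constantly along $\partial M$, and give a solution on $M'$. Then $f_0$ is equivariantly homotopic to a solution relative to $\partial M$.
\end{proposition}

\begin{proof}
By induction we may assume that there is one $0$-surgery. Take an embedded circle $\gamma\subset M'$ which crosses the belt sphere of the $1$-handle once. By surjectivity we can choose it with trivial image in $\Gamma$. By Lemma \ref{van} it is homotopic to a vanishing circle $C$.

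If $n\geq4$, then $C$ is ambient isotopic to $\gamma$. Attach a $2$-handle along $C$ by Lemma \ref{handle}. The equivariant map extends over it and is a solution at the new end. The two handles cancel, so the whole trace is $M\times[0,1]$. This gives the homotopy.

Let $n=3$ in (B). Up to isotopy, $\gamma$ is obtained from $C$ as follows. We push thin fingers out of $C$ along disjoint arcs $a_j$ ending at points $z_j\in C$. We then clasp the tip of each finger with $C$ inside a small ball $B_j$ about $z_j$. The clasp is a crossing change, so it is effected by $\pm1$-surgery on an unknot $O_j\subset B_j$. Take the $a_j$ and $z_j$ generic, and produce the fingers by pushing the defining arc of $C$ along the developed images of the $a_j$. Then $C$ remains a vanishing circle. It also acquires the twins of these fingers. They miss the balls $B_j$ and can be retracted, so they do not affect the isotopy class of $C\cup\bigcup O_j$.

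Lift $z_j$ to a point $x_1$, and let $\Delta'_j$ be the image of the corresponding lift of $B_j$. Choose two further points $x_2,x_3$ in the fiber of $x_1$ so that the lifts of $\Delta'_j$ at them contain the twins of both arcs of $C\cap B_j$. Enlarge $\Delta'_j$ to a ball $\Delta_j$ by thin neighborhoods of two generic tails which give elements of $R(x_1,x_2)$ and $R(x_1,x_3)$. The three sheets form a $3$-fold covering $W_j\to\Delta_j$ with connected boundary. If the balls and fingers are small enough, the $W_j$ embed disjointly in $M'$, and $W_j\cap C$ consists of the two arcs and their twins.

Apply Lemma \ref{handle} in a still thinner neighborhood of $C$, with the new branch arcs transverse to the spheres $\partial\Delta_j$. Then $W_j$ becomes a $3$-fold covering $W'_j\to\Delta_j$ which contains $O_j$ and is simple on its connected boundary. By Theorem \ref{be} we may replace $W'_j$ with the result of the surgery on $O_j$. Thus surgery on $C\cup\bigcup O_j$ yields a manifold with a branched structure. Blowing down the $O_j$ turns $C$ into $\gamma$. Hence the whole trace is the interior connected sum of $M\times[0,1]$ with copies of $\pm\mathbb{CP}^2$. The $\Gamma$-covering extends over it, so the new end is $M$ with its original holonomy. Since $X$ is contractible, the solution is homotopic to $f_0$.
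\end{proof}

\section{Proof of Theorem \ref{main}}

Let $\Gamma$ be nondiscrete and $\vol(\rho)>0$. Take $f$ as in the Introduction, with small simplices and with the vertices in general position. Each $n$-simplex of $M$ is then positive or negative. The following packing lemma is of a kind familiar in scissors congruence (compare \cite{Sa}).

\begin{lemma}\label{pack}
The negative simplices can be cut into convex $n$-polytopes $c_1,\dots,c_l$ for which there are pairwise disjoint polytopes $c'_1,\dots,c'_l$ in the interiors of positive simplices, such that suitable lifts of $c_i$ and $c'_i$ have the same image under $f$.
\end{lemma}

\begin{proof}
(Case: $X=\mathbb H^n$) If $\Gamma$ preserved a point or a proper totally geodesic subspace, we could take $f$ into it, and $\vol(\rho)$ would vanish. The same holds if $\Gamma$ fixes a point at infinity, because in the upper half space the volume form is a multiple of the differential of the invariant form $t^{1-n}dx_1\wedge\dots\wedge dx_{n-1}$. A subgroup with none of these properties is discrete or dense \cite[Section 4.4]{CG}. So $\Gamma$ is dense in $G$.

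Let $V_+>V_-$ be the total volumes of the positive and negative simplices. Choose $\lambda>1$ with $\lambda^{2n+2}V_-<V_+$. Take a neighborhood $U$ of the origin of the projective model with two properties. First, hyperbolic and Euclidean volume differ on $U$ by a factor at most $\lambda$. Second, every coordinate cube in $U$ of side $\delta$ is carried by an element of $G$ into the interior of every coordinate cube in $U$ of side $\lambda^2\delta$. This is possible since transvections between points near the origin are $C^1$-close to the identity.

Subdivide so that each simplex is congruent to one in $U$. The grid of side $\delta$ cuts the negative ones into at most $(\lambda V_-+o(1))\delta^{-n}$ pieces. The positive ones contain at least $(\lambda^{-1}V_+-o(1))(\lambda^2\delta)^{-n}$ cubes of the grid of side $\lambda^2\delta$. For small $\delta$ we can therefore move each piece into the interior of a cube of its own by an element of $G$. By density we can use elements of $\Gamma$.

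(Case: $X=\R^n$) Since $\vol(\rho)\neq0$, $\Gamma$ spans $\R^n$. In suitable positively oriented coordinates its closure is $\R^k\times\Z^{n-k}$ with $k\geq1$. Then $f$ induces a map from $M$ to $T=\R^{n-k}/\Z^{n-k}$. For $b\in T$ let $V_\pm(b)$ be the total $k$-volume of the slices over $b$ of the positive and negative simplices. By general position no facet is parallel to $\R^k$, so $V_\pm$ are continuous. By Stokes' theorem $V_+-V_-$ is constant. Its integral over $T$ is the volume, so it is positive. Choose $\lambda>1$ with $\lambda^kV_-<V_+$ on $T$.

Cut the negative simplices into \emph{columns} by the grid of side $\delta$ in $\R^k$. A \emph{slot} is a pair consisting of a positive simplex $\sigma$, placed in $\R^n$ by a fixed lift, and a cube $Q$ of the grid of side $\lambda\delta$ in $\R^k$. It is \emph{available} at $b$ if $Q\times\tilde b\subset\Int\sigma$ for a lift $\tilde b$ of $b$. The slices are convex. Hence, uniformly in $b$, there are at most $(V_-(b)+o(1))\delta^{-k}$ columns over $b$ and at least $(V_+(b)-o(1))(\lambda\delta)^{-k}$ available slots. Fix $\delta$ so that the second number exceeds the first by $n2^n+3^n$ everywhere.

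We treat the columns one at a time. We cut each into pieces by a fine grid in $\R^{n-k}$, whose hyperplanes differ modulo $\Z^{n-k}$ from all those used before, and assign a slot to each piece as follows. Call a slot \emph{free} at $b$ if it is available at $b$ and is not assigned to a piece over $b$ of an earlier column. This is an open condition on $b$. A point $b$ lies on hyperplanes of at most $n$ of the grids. So the earlier pieces over $b$ outnumber the earlier columns over $b$ by at most $n2^n$, and at least $3^n$ slots are free at $b$. If the new grid is fine enough, each of its cubes has $3^n$ slots which are free on the whole cube. We choose among them successively, so that touching cubes receive different slots.

Pieces in the same slot now have disjoint projections to $T$. Each piece is carried into $\Int\sigma\cap(\Int Q\times\R^{n-k})$, for its slot $(\sigma,Q)$, by an element of $\R^k\times\Z^{n-k}$, and hence by an element of $\Gamma$. The images are disjoint.
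\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $i=1,\dots,l$ in turn, remove $\Int c_i$ and $\Int c'_i$ and identify their boundaries by means of $f$. Each $c'_j$ is disjoint from all the other polytopes. Hence the later $c_j$ and $c'_j$ remain disjoint embedded balls. Since they have opposite signs, each step is a $0$-surgery. The $\Gamma$-covering and $f$ extend over its handle $c_i\times[0,1]$ by projection to $c_i$. At the end only positive polytopes remain, and a triangulation of them is a branched structure. Proposition \ref{cancel} gives a branched structure on $M$ with holonomy $\rho$. The converse is clear.
\end{proof}

\section{Removal of a sheet}

We now cancel a negative copy of $S^n$ against a covering in the same way. The place of Lemma \ref{pack} is taken by a coloring argument. Colorings and branched coverings have been related in \cite{IJ} and \cite{Wi}. The next lemma is essentially due to Izmestiev \cite{Iz}. In a \emph{coloring}, adjacent vertices have different colors.

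\begin{lemma}\label{color}
Let a triangulated $(j-1)$-sphere $K$ be colored from a set of at least $j+1$ colors. Then $K$ is the boundary and a full subcomplex of a triangulated $j$-ball to which the coloring extends.
\end{lemma}

\begin{proof}
The case $j=0$ is trivial. Fix a color $c$. By induction, the link of each vertex $v$ of color $c$ bounds a $(j-1)$-ball $E_v$ colored without $c$, in which it is full. Replacing the stars of these vertices with the $E_v$, we obtain a triangulated sphere without the color $c$. Take its cone with an apex of color $c$, and attach the balls $v*E_v$ along the $E_v$.
\end{proof}

\begin{lemma}\label{lift}
Let $f:M\to S^n$ be moderate of degree $d\geq n+1$. Then $f$ is simplicial for triangulations in which the $n$-cells $D_v$ of $S^n$ lift homeomorphically to pairwise disjoint cells $B_v\subset M$ consisting of regular points.
\end{lemma}

\begin{proof}
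Make $f$ simplicial. For a $j$-simplex $\sigma$ of $S^n$, let $C(\sigma)$ be the set of simplices over $\sigma$ with regular interior. It has at least $d-(n-j)\geq j+1$ elements. If $\tau$ is a face of $\sigma$, each element of $C(\tau)$ is a face of exactly one simplex over $\sigma$. This defines compatible injections $C(\tau)\to C(\sigma)$.

Using Lemma \ref{color} in order of increasing dimension, triangulate each $\sigma$ anew and color it from $C(\sigma)$, extending what is given on $\partial\sigma$. By fullness we obtain a triangulation of $S^n$, which we pull back to $M$. For a vertex $v$ let $s(v)$ be the point over $v$ in its color. It is regular, so its dual cell $B_v$ consists of regular points and is mapped homeomorphically onto $D_v$. If $v$ and $w$ are adjacent, the unique lifts of the edge $vw$ at $s(v)$ and at $s(w)$ are different, since the colors differ. So $s(v)$ and $s(w)$ are never adjacent, and $B_v\cap B_w=\emptyset$.
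\end{proof}

\begin{proposition}\label{remove}
Let $f:M\to S^n$ be moderate of degree $d\geq n+1$. There is a moderate covering $Z\to S^n\times[-1,1]$ with ends $f$ and $f'\sqcup id_{S^n}$, where $f':M'\to S^n$ is moderate of degree $d-1$. If the last sphere is capped by a ball, then $Z$ becomes $M\times[0,1]$ with $1$-handles attached.
\end{proposition}

\begin{proof}
Map $M\times[-1,0]\sqcup S^n\times[0,1]$ to $S^n\times[-1,1]$ by $f\times id$ and the inclusion. Identify $B_v\times0$ with $D_v\times0$ by $f$, for one $v$ at a time. Since the $B_v$ are disjoint, each step identifies two disjoint balls in the boundary of a manifold. It thus amounts to attaching a $1$-handle. The boundary remaining at level $0$ is a closed manifold $M'$. It is obtained from $M\setminus\bigcup\Int B_v$ by identifying those points of $\bigcup\partial B_v$ which have the same image. Hence $f$ induces a positive map $f':M'\to S^n$ of degree $d-1$. We obtain $Z$ by adding the collar $M'\times[0,1]$, mapped by $f'\times id$. After capping, $S^n\times[0,1]$ is a $0$-handle, which cancels the first $1$-handle.

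The points $y$ of an open $j$-simplex which lie in exactly $i+1$ cells $D_v$ form a set of dimension $j-i$. The construction affects only $i+1$ regular points over such a $y$. Since $r_f(y)\leq n-j$, we have
\[
r_{f'}(y)\leq r_f(y)+i\leq n-(j-i),\qquad r_Z(y,0)\leq r_f(y)+i+1\leq n+1-(j-i).
\]
Over the other levels $Z$ is a product. Hence both coverings are moderate.
\end{proof}

\begin{corollary}\label{relremove}
Let $f:W\to D^n$ be moderate of degree at least $n+1$, with boundary $\varphi\sqcup id_{S^{n-1}}$, where $\varphi$ is moderate. Then $\varphi$ extends to a moderate covering of $D^n$ by a manifold obtained from $W$ by capping the last sphere and performing $0$-surgeries.
\end{corollary}

\begin{proof}
Add a cone on each component of $\partial W$. We obtain a map to $S^n=D^n\cup\mathrm{cone}(S^{n-1})$, which is a moderate covering of manifolds except over the apex $\infty$. In the proof of Lemma \ref{lift} a vertex needs only one regular preimage. Let $s(\infty)$ be the apex of the cone on the last sphere, and construct $f'$ as above. The other apexes are untouched. Hence $f'$ is the cone on $\varphi$ near $\infty$ and is moderate elsewhere. Remove a small conical neighborhood of $\infty$ and its preimage.
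\end{proof}

\section{Coverings of discs}

Here the cobordisms of Proposition \ref{remove} are used to construct coverings in the next dimension.

\begin{proposition}\label{disc}
Let $m\geq1$. Every moderate covering $\varphi$ of $S^m$ by a disjoint union of spheres extends to a moderate covering of $D^{m+1}$ by a disjoint union of balls.
\end{proposition}

\begin{proof}
Suppose that each component has a moderate extension $g_i$. Compose the $g_i$ successively with homeomorphisms of $D^{m+1}$, fixed on the boundary, so that the sets $\{r_{g_i}\geq k\}$ for different $i$ are in general position in the interior. Since $r$ is additive and $\varphi$ is moderate, the union is moderate. So we may assume that $\varphi:S^m\to S^m$, of degree $e$. If $e\leq m+1$, we take the cone.

If $m=1$, take a simple covering $g:D^2\to D^2$ of degree $e$. If $m=2$, then $\varphi$ is simple. By the L\"uroth--Clebsch theorem, simple coverings $S^2\to S^2$ of the same degree are equivalent under orientation preserving homeomorphisms (see \cite{BE2}). So $\varphi$ is equivalent to the boundary of $g\times id_{[0,1]}$.

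Let $m\geq3$ and $e\geq m+2$. We construct the extension over successive shells of $D^{m+1}$, going inwards. Apply Proposition \ref{remove} $e-m$ times. We arrive at a moderate covering $g:V\to S^m$ of degree $m$ together with $e-m$ trivial sheets. We keep one trivial sheet $\Sigma$, and continue the others trivially to the center. If $\Sigma$ were capped too, the manifold built so far would be $S^m\times[0,1]$ with $1$-handles, and $V$ would be its inner boundary.

Choose a bouquet of circles $\gamma_i$ in $V$ such that $\gamma_i$ crosses the $i$-th belt sphere once and misses the others. Since $m\geq3$, we may assume that $g$ embeds it in the complement of the branch set. Let $\Delta$ be a small ball about the image of the base point. Join $V$ to $\Sigma$ over $\Delta$ by Lemma \ref{handle} with $p=1$. This creates a branch sphere $S^{m-2}$ in $\Delta$. Prolong the arcs $g(\gamma_i)\setminus\Int\Delta$ disjointly inside $\Delta$ until both of their ends reach this sphere. The lifts of the $i$-th arc along $\gamma_i$ and in $\Sigma$ form a vanishing circle, which meets the belt spheres as $\gamma_i$ does. Attach $2$-handles along these circles by Lemma \ref{handle}. They cancel the $1$-handles. The inner boundary is therefore a sphere, which covers $S^m$ moderately with degree $m+1$. We finish with its cone.

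We have extended $\varphi$ to a moderate covering $Y\to D^{m+1}$. Cut $Y$ along $\Sigma$ and cap both sides. One cap completes the trivial sheet. The other is a $0$-handle, which cancels the handle joining $V$ to $\Sigma$. All the other handles cancel as above, so the result is a ball. Hence $Y$ is obtained from a ball by one $0$-surgery. Since $m+1\geq4$, $e\geq3$ and the target is contractible, case (A) of Proposition \ref{cancel} completes the proof.
\end{proof}

\begin{corollary}\label{moderate}
Let $f:M\to N$ be a branched covering which is moderate on the boundary. Then there is a moderate covering $f':M\to N$ which agrees with $f$ on $\partial M$. If $N$ is closed, then $f'$ can be chosen cobordant to $f$.
\end{corollary}

\begin{proof}
Keep $f$ over the cells in $\partial N$ and over the cells of dimension at most $1$. It is moderate there by (2-iii). Over the other cells $\tau$, in order of increasing dimension, redefine it on the union of balls $f^{-1}(\tau)$ by (2-i) and Proposition \ref{disc}. To obtain the cobordism, extend over the balls $f^{-1}(\tau)\times[0,1]$ inductively by coning.
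\end{proof}

\begin{proposition}\label{ext}
Let $W$ be a manifold of dimension $k\geq2$, and let $\varphi:\partial W\to S^{k-1}$ be moderate of degree $d\geq k$. After $0$-surgeries on $W$, $\varphi$ extends to a moderate covering of $D^k$.
\end{proposition}

\begin{proof}
We begin as Alexander does in \cite{Al}. Extend $\varphi$ as a product over collars, and map the rest of $W$ nondegenerately into $\Int D^k$. Replace each negative $k$-simplex with the closure of the complement of its image in $D^k$. This is a ball with one hole. If there were $c$ negative simplices, we obtain a branched covering of $D^k$ by $W$ with $c$ holes. Its boundary consists of $\varphi$ and $c$ trivial sheets. Make it moderate by Corollary \ref{moderate}. Then apply Corollary \ref{relremove} in the degrees $d+c,\dots,d+1$, all of which are at least $k+1$.
\end{proof}

\section{Proof of Theorem \ref{cover}}

\begin{proposition}\label{rel}
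Let $N$ be a connected $n$-manifold. Let $f:(M,\partial M)\to(N,\partial N)$ have degree $d\geq n$ and be a moderate covering over each component of $\partial N$. Then there are $0$-surgeries on $M$ and an extension of $f$ over their trace, constant along $\partial M$, which is a moderate covering at the other end.
\end{proposition}

\begin{proof}
We work with decompositions of $M$ over the cells of $N$, in the manner of \cite{BRS}. A \emph{dissection} is a family of subpolyhedra $M_\tau$, indexed by the cells $\tau$ of $N$, such that each point of $M$ has a neighborhood $U$ and an open embedding $h:U\to N$ with $h^{-1}(\tau)=U\cap M_\tau$ for all $\tau$. Then $M_\tau$ is a manifold whose boundary is the union of the $M_{\tau'}$ for $\tau'\subset\partial\tau$. It is oriented by pulling back the coorientation of $\tau$.

Make $f$ simplicial and nondegenerate with $f^{-1}(\partial N)=\partial M$. Then $M_\tau=f^{-1}(\tau)$ is a dissection. Indeed, near an interior point of the cell dual to a simplex $\sigma$, the cell structure is a product with that of $\sigma$, and $f$ is an isomorphism on $\sigma$.

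Let $\tau\not\subset\partial N$ have dimension $k$. Any two interior points of $M_\tau$ have neighborhoods $D^k\times E$, where $E$ is one and the same conical ball normal to $\tau$, and the dissection is pulled back from $E$. Remove their interiors and identify their boundaries by $a\times id_E$. Here $a$ is the identity or a reflection, whichever gives an oriented manifold. For $k=0$ this is possible if the points have opposite signs. We obtain a $0$-surgery on $M$ which induces a $0$-surgery on $M_\tau$. The result is again dissected, since the dissection is a product near the two boundary spheres. Only the $M_{\tau'}$ with $\tau'\supset\tau$ are changed.

We now construct compatible moderate coverings $M_\tau\to\tau$ of degree $d$ by induction on $k=\dim\tau$. Over $\partial N$ they are given, by (2-iii). If $k=0$, the signs of the points of $M_\tau$ add up to $d$, and we cancel all negative points by $0$-surgeries. If $k=1$, then $M_\tau$ consists of circles and of $d$ arcs joining the fibers over the two ends. We absorb the circles into an arc by $0$-surgeries and map each arc homeomorphically. If $k\geq2$, the covering of $\partial\tau$ is moderate by (2-i). Since $d\geq k$, Proposition \ref{ext} applies.

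In the end we have a moderate covering of $N$. Give the trace and its handles the product decompositions. At both ends the map sends the part indexed by $\tau$ into $\tau$. Since the cells are contractible, it extends over the trace cell by cell.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
(i) For $n=3$ this is \cite{Ed}. For $n\geq4$ apply Proposition \ref{rel} and then case (A) of Proposition \ref{cancel}.

(ii) Let $M$ be the connected sum of $d$ copies of $N$ and the torus $T^n$. Let $f:M\to N$ collapse the torus summand and map each copy of $N$ by the standard map of degree $1$. It has degree $d$ and is surjective on $\pi_1$. Let $u_1,\dots,u_n\in H^1(M;\mathbb Q)$ be the standard classes of the torus, and set $u_I=\prod_{i\in I}u_i$. The Gysin homomorphism satisfies $f_!(u_1\cdots u_n)\neq0$. For every other nonempty $I$ we have $f_!(u_I)=0$, because $u_I$ is dual to a torus of positive dimension which is mapped to a point.

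Suppose that $f$ is homotopic to a branched covering. Let $Y\subset M^d$ consist of the tuples which list a fiber with its local degrees as multiplicities. Let $p_j:Y\to M$ and $q:Y\to N$ be the projections. Since $N$ is the quotient of $Y$ by the symmetric group, $q^*$ is injective in rational cohomology. Since $f_!$ is the transfer, $q^*f_!=\sum_jp_j^*$ (compare \cite{BE1}). Consider the sum of $p_{j_1}^*u_1\cdots p_{j_n}^*u_n$ over all tuples of distinct indices. It is empty, as $d<n$. By inclusion and exclusion it is a linear combination of the products $\prod_Iq^*f_!(u_I)$, one for each partition of $\{1,\dots,n\}$ into blocks $I$. The partition with one block has coefficient $\pm(n-1)!$, and all the other products vanish. Hence $f_!(u_1\cdots u_n)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{haupt}]
The periods define $\rho$ with $\vol(\rho)=v>0$, so $\Gamma$ spans $\R^n$. If $\Gamma$ is not a lattice, we use Theorem \ref{main}. Otherwise we use Theorem \ref{cover} (i) for $N=\R^n/\Gamma$. The $\omega_i$ are the differentials of the coordinates of the developing map. Conversely, such forms integrate to a branched structure. So the last assertion follows from Theorem \ref{cover} (ii).
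\end{proof}

\section{Cobordisms of branched coverings}

\begin{proof}[Proof of Theorem \ref{cob}]
(i) A branched covering determines a bordism class of degree $d$, which depends only on its cobordism class. By Proposition \ref{rel} in dimension $n$, every bordism class of degree $d$ arises. Suppose that two coverings are bordant. By Corollary \ref{moderate} we may assume that they are moderate. A bordism $W$ between them, together with a function $W\to[0,1]$ equal to $0$ and $1$ on the two ends, gives a map $W\to N\times[0,1]$ of degree $d\geq n+1$. Proposition \ref{rel} in dimension $n+1$ replaces it with a branched covering having the same ends.

(ii) The volume is a bordism invariant, and it is positive for a branched structure. Conversely, take a representative of a class of positive volume. Since $\Gamma$ is finitely generated, $0$-surgeries over $K(\Gamma,1)$ make it connected and make its fundamental group surject onto $\Gamma$. Theorem \ref{main} then provides the branched structure.
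\end{proof}

\end{document}
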